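\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,booktabs,enumitem,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gfr}{\mathfrak{g}}
\newcommand{\tfr}{\mathfrak{t}}
\newcommand{\cfr}{\mathfrak{c}}
\newcommand{\lfr}{\mathfrak{l}}
\newcommand{\zfr}{\mathfrak{z}}
\newcommand{\Dfr}{\mathfrak{D}}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Spr}{\mathrm{Spr}}
\newcommand{\SPR}{\mathbf{Spr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\vf}{\mathsf{v}}
\newcommand{\Ev}{\mathsf{E}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
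\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{Singular Hitchin fibers and compound Du Val singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The characteristic polynomial of a Higgs field on a disc defines an affine Springer fiber and, through the subregular Slodowy slice, a compound Du Val threefold singularity. We prove that the threefold singularity alone determines the affine Springer fiber as an algebraic variety. One needs to know neither its projection to the disc nor the structure group. For non-simply-laced groups the same holds once the threefold is equipped with its folding symmetry. This extends the relation between Hitchin systems and Calabi--Yau threefolds to singular fibers. It also yields isomorphisms between affine Springer fibers of different groups, for instance $\mathrm E_8$ and $\mathrm E_6$, and a classification of all simply-laced affine Springer fibers of dimension at most four.
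\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}
A threefold singularity is \emph{compound Du Val} (cDV) if it carries a function $t$ whose zero locus is an $\mathrm{ADE}$ surface singularity. The isolated ones are exactly the Gorenstein terminal singularities \cite{Reid}. The threefold determines neither the function nor the $\mathrm{ADE}$ type. For example,
\begin{equation}\label{eq:2345}
\mathrm E_6\quad\xleftarrow{\ \ w=0\ \ }\quad\{x^2+y^3+z^4+w^5=0\}\quad\xrightarrow{\ \ z=0\ \ }\quad\mathrm E_8 .
\end{equation}

Lie theory enters once $t$ is chosen. Let $G$ be the simply connected group of the resulting type, $\chi\colon\gfr\to\cfr=\tfr/W$ its adjoint quotient, and $S\subset\gfr$ a subregular Slodowy slice. By the theorem of Brieskorn and Slodowy \cite{Bri,Slo}, the threefold is the pullback $X_a$ of $S\to\cfr$ along a germ $a\colon(\C,0)\to(\cfr,0)$. The same germ is the characteristic polynomial of a regular Higgs field $\gamma\in\gfr(\Oc)$, where $\Oc=\C\{t\}$. It therefore defines an \emph{affine Springer fiber}
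\[
\Spr_a=\{gG(\Oc)\in\Gr_G\mid \Ad(g^{-1})\gamma\in\gfr(\Oc)\}
\]
in the affine Grassmannian. We give it its reduced structure. A commutative group $P_a$ acts on it with a dense free orbit. Both constructions also make sense for non-simply-laced $G$. In that case $X_a$ carries an action of the group $\Cc$ of graph automorphisms used for folding.

Globally, a point $b$ of the Hitchin base of a curve $\Sigma$ defines a quasi-projective Calabi--Yau threefold $X_b\to\Sigma$. For general $b$, its intermediate Jacobian is the Hitchin fiber. This is due to Diaconescu, Donagi and Pantev \cite{DDP} in the simply-laced case, and the folded case is the subject of \cite{Beck,BDW}. When $X_b$ becomes singular, its local models are the $X_a$, while the Hitchin fiber is assembled from the $\Spr_a$. Does the threefold still govern the Hitchin fiber?

In type $\mathrm A$ the spectral curve provides a link. There $X_a=\{yz=f(x,t)\}$, and $\Spr_a$ is the \emph{Jacobian factor} of the plane curve $f=0$, that is, the variety of its fractional ideals of index zero. This description does not mention the projection to the $t$-line. For a general group no such curve is available, since the cameral curve depends on the projection. Our main result says that the threefold can take its place.

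\begin{introthm}[Theorem \ref{thm:main}]\label{thm:A}
Let $G,G'$ be simply connected simple groups of type $\mathrm{ADE}$, possibly of different ranks. Let $a\colon(\C,0)\to(\cfr,0)$ and $a'\colon(\C,0)\to(\cfr',0)$ be germs not contained in the discriminants. Then
\[
X_a\cong X_{a'}\ \text{ as germs of complex spaces}\quad\Longrightarrow\quad\Spr_a\cong\Spr_{a'}\ \text{ as varieties},
\]
equivariantly for an isomorphism $P_a\cong P_{a'}$. The same holds for non-simply-laced groups if the isomorphism $X_a\cong X_{a'}$ is $\Cc$-equivariant.
\end{introthm}

So every Gorenstein terminal threefold singularity $X$ has an affine Springer fiber $\Spr(X)$ with symmetry group $P(X)$, well defined up to isomorphism. Together with Ng\^o's product formula, this answers the question above.

\begin{introthm}[Theorem \ref{thm:hitchin}]\label{thm:B}
Let $b$ be a point of the Hitchin base of a simple group whose cameral curve is reduced. Let $\mathcal M_b$ be the Hitchin fiber and $\mathcal P_b$ its Prym stack. Then there is a $\mathcal P_b$-equivariant universal homeomorphism
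\[
\mathcal P_b\times^{\prod_yP(X_b,y)}\prod_y\Spr(X_b,y)\longrightarrow\mathcal M_b ,
\]
where $y$ runs through the singular points of $X_b$ modulo $\Cc$. In particular, the singularities of $X_b$, with the actions of their stabilizers in $\Cc$, determine $[\mathcal M_b/\mathcal P_b]$ up to homeomorphism, independently of the curve and of the group.
\end{introthm}

Theorem \ref{thm:A} also has consequences in which no threefold appears. Write $\Spr(\Delta,\frac kh)$ for the affine Springer fiber of type $\Delta$ with $a=(0,\dots,0,t^k)$, where $h$ is the Coxeter number. It is homogeneous of slope $k/h$.

\begin{introthm}[Corollaries \ref{cor:iso} and \ref{cor:small}]\label{thm:C}\hfill
\begin{enumerate}[label=\roman*)]
\item There are isomorphisms
\begin{align*}
\Spr(\mathrm E_8,\tfrac4{30})&\cong\Spr(\mathrm E_6,\tfrac5{12}),&
\Spr(\mathrm E_8,\tfrac3{30})&\cong\Spr(\mathrm D_4,\tfrac56),\\
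\Spr(\mathrm E_6,\tfrac3{12})&\cong\Spr(\mathrm D_4,\tfrac46),&
\Spr(\mathrm F_4,\tfrac2{12})&\cong\Spr(\mathrm B_2,\tfrac34).
\end{align*}
For every $\mathrm{ADE}$ diagram $\Delta$, the variety $\Spr(\Delta,\frac2h)$ is the Jacobian factor of the simple plane curve singularity of type $\Delta$.
\item Every simply-laced affine Springer fiber of dimension $\delta$ already occurs for a simply-laced semisimple group of rank at most $2\delta$.
\item If $\delta\le4$, it is a product of Jacobian factors of simple plane curve singularities, or a fourfold of type $\mathrm D_4$ and slope $\frac12$ attached to a smooth plane cubic. In particular, its homology is pure.
\end{enumerate}
\end{introthm}

To prove Theorem \ref{thm:A}, we join the two functions on $X$ by a pencil $t_s$. Locally in $s$, the pencil is classified by a map $a(s,t)$ to a single space $\cfr$. We show that this map solves a first order evolution equation which lifts from characteristic polynomials to Higgs fields:
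\[
\partial_s\Phi=d\xi_\Phi(\partial_t\Phi)+\eta(\Phi),\qquad \xi,\eta\colon\gfr\to\gfr\ \text{ equivariant}.
\]
Here $\xi$ and $\eta$ may depend on $(s,t)$. The equation is compatible with gauge transformations, and it is solvable for all holomorphic initial data, regular or not. Its flow therefore moves Higgs bundles on a disc together with a framing along the boundary. A priori, the framing could acquire essential singularities inside the disc. We exclude this using the compactness of the components of $\Spr_a$.

\subsection{Relation to other works}
For $G$ and $G'$ both of type $\mathrm A$, independence of the projection follows from the spectral correspondence \cite{BNR,Lau}. For general groups, cameral covers describe the open set of regular Higgs fields \cite{DG}. The results of \cite{DDP,Beck,BDW} concern smooth threefolds, for which all the $\Spr_a$ are points. Ng\^o \cite{Ngo} compares parts of the cohomology of affine Springer fibers for different groups of the same rank. To our knowledge, isomorphisms of varieties such as those in Theorem \ref{thm:C} i) were not known.

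Theorem \ref{thm:A} agrees with expectations from physics. Argyres--Douglas theories can be engineered both from quasi-homogeneous cDV singularities and from wild Hitchin systems \cite{CNV,WX}, and their relation to homogeneous affine Springer fibers is studied in \cite{SXY}. For the resulting dualities in type $\mathrm A$, see \cite{Dou}. The idea that Higgs fields record data attached to a singular threefold is central to \cite{AHK}.

Several ingredients of the proof have a history. The product on vector fields in Section \ref{ss:cov} is K.~Saito's, and evolution equations on $\cfr$ built from it are familiar from Frobenius manifolds \cite{Dub}. Our lift to $\gfr$ rests on a theorem of Solomon and Terao \cite{ST}. It plays the role that diffeomorphisms of $T^*\Sigma$ play for classical groups, compare \cite{Tho}. The compactness argument in Lemma \ref{lem:good} is adapted from the proof that based holomorphic maps from compact manifolds to loop groups consist of rational loops \cite{Ati}.

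\subsection{Structure}
Section \ref{s:slices} collects the singularity theory that we need, in a form which covers the simply-laced and the folded cases at once. In Section \ref{s:springer} we attach an affine Springer fiber to a threefold with a chosen function. Section \ref{s:flow} shows that the choice does not matter, which proves Theorem \ref{thm:A}. Theorems \ref{thm:B} and \ref{thm:C} are deduced in Section \ref{s:appl}. A running example, relating $\mathrm F_4$ and $\mathrm B_2$, accompanies the argument.

\subsection{Notation}
\begin{itemize}
\item $\gfr$: a simple complex Lie algebra of rank $r$, with Cartan subalgebra $\tfr$, Weyl group $W$ and Coxeter number $h$.
\item $G$, $G_{\mathrm{ad}}$: its simply connected and adjoint groups. We fix a faithful representation $G\subset SL(V)$.
\item $\chi=(p_1,\dots,p_r)\colon\gfr\to\cfr$: the adjoint quotient. The $p_i$ are homogeneous of degrees $d_1\le\dots\le d_{r-1}<d_r=h$, and $u_1,\dots,u_r$ are the corresponding coordinates on $\cfr$.
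\item $\Dfr\subset\cfr$: the discriminant. Its reduced equation $\mathrm{disc}$ is the product of all roots.
\item $\Oc=\C\{t\}$, $K=\Oc[t^{-1}]$, and $\Gr_G=G(K)/G(\Oc)$.
\item $\Cc$: a finite group, which is trivial in the simply-laced case of Theorem \ref{thm:A}.
\end{itemize}

\section{Slodowy slices and threefold singularities}\label{s:slices}

\subsection{Slices with symmetry}\label{ss:slices}
Let $e\in\gfr$ be a subregular nilpotent element, with opposite element $e^-$ in an $\mathfrak{sl}_2$-triple. Put $S=e+\ker\mathrm{ad}(e^-)$ and $\sigma=\chi_{|S}$. For $\gfr=\mathfrak{sl}_2$ this means $e=e^-=0$ and $S=\gfr$. We use the following results from \cite[\S\S6--8]{Slo}.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} The slice has dimension $r+2$ and is transversal to the adjoint orbits. The critical points of $\sigma$ are the non-regular elements of $S$. They are all subregular, and their image is $\Dfr$.
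\item\label{S2} There is a $\C^*$-action contracting $S$ to $e$ for which $p_i$ has weight $2d_i$. On $T_eS$, the differentials $dp_1,\dots,dp_{r-1}$ are independent and $dp_r$ vanishes.
\item\label{S3} The fiber $Y=\sigma^{-1}(0)$ is an $\mathrm{ADE}$ singularity. It has the type of $\gfr$ if $\gfr$ is simply-laced. For $\gfr$ of type $\mathrm B_r,\mathrm C_r,\mathrm F_4,\mathrm G_2$, it has type $\mathrm A_{2r-1},\mathrm D_{r+1},\mathrm E_6,\mathrm D_4$ respectively.\footnote{We follow Slodowy's labeling. In \cite{BDW}, the singularities are labeled by the dual diagrams.} In these four cases $\Dfr$ has two components. A general fiber over the component of short roots has one singular point, and a general fiber over the component of long roots has more than one.
\item\label{S4} Let $\Cc$ be trivial for simply-laced $\gfr$, $\Z/2\Z$ for $\mathrm B_r,\mathrm C_r,\mathrm F_4$, and $\Z/3\Z$ for $\mathrm G_2$.\footnote{Slodowy uses the symmetric group $\mathfrak S_3$ for $\mathrm G_2$. Both groups have the same invariants in $T^1_Y$, and either may be used here.} There is a homomorphism $\Cc\to G_{\mathrm{ad}}$ whose image fixes $e$ and $e^-$ and for which the Kodaira--Spencer map $T_0\cfr\to T^1_Y$ of $\sigma$ is an isomorphism onto $(T^1_Y)^\Cc$.
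\end{enumerate}
In particular, the Kodaira--Spencer map is always injective. To avoid case distinctions, we turn \ref{S4} into a definition.

\begin{dfn}
Let $\Cc$ be a finite group. A \emph{$\Cc$-slice} is a slice $S\subset\gfr$ as above together with a homomorphism $\Cc\to G_{\mathrm{ad}}$ whose image fixes $e$ and $e^-$, such that the Kodaira--Spencer map has image $(T^1_Y)^\Cc$.
\end{dfn}

Fix a $\Cc$-slice. By \ref{S2}, we can complete $p_1,\dots,p_{r-1}$ to global homogeneous coordinates on $S$ by three functions $x=(x_1,x_2,x_3)$ spanning a representation of $\Cc$. Then
\[
S=\{F=0\}\subset\C^3\times\cfr,\qquad F(x,u)=u_r-p_r(x,u_1,\dots,u_{r-1}),
\]
and $F$ is $\Cc$-invariant. Put $F_i=\partial F/\partial u_i$, so that $F_r=1$. For a vector or vector field $w=\sum w_i\,\partial/\partial u_i$, put $F_w=\sum w_iF_i$.

The graded complete intersection $\C[x,u]/(\partial_xF)$ is finite and free over $\C[\cfr]$, and its fiber at $0$ is $T^1_Y$. Hence the critical set of $\sigma$ is finite over $\cfr$, and $e$ is its only point over $0$. By Nakayama's lemma,
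\begin{equation}\label{eq:R}
\Rc:=\big(\C[x,u]/(\partial_xF)\big)^\Cc=\bigoplus_{i=1}^r\C[\cfr]\,F_i .
\end{equation}

For $a\colon(\C,0)\to(\cfr,0)$, let $X_a$ be the germ at the origin of $a^*S=\{F(x,a(t))=0\}$. By \ref{S1} and generic smoothness, $X_a$ has at most an isolated singularity if and only if $a$ is not contained in $\Dfr$.

\begin{dfn}
Let $X$ be a threefold germ with at most an isolated singularity and with an action of $\Cc$. An invariant function $t\colon X\to(\C,0)$ is a \emph{Du Val function} if there are a $\Cc$-slice, a germ $a$ and an equivariant isomorphism $X\cong X_a$ over $(\C,0)$. We call these data a \emph{presentation} of $(X,t)$.
\end{dfn}

\begin{ex}\label{ex:1}
Our running example is
\[
X=\{x^4+y^3+z^2+w^2=0\},\qquad \Cc=\Z/2\Z\ \text{ acting by }\ (x,y,z,w)\mapsto(-x,y,-z,w).
\]
In suitable coordinates, the slices of types $\mathrm F_4$ and $\mathrm B_2$ are
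\[
x^4+y^3+z^2+u_1x^2y+u_2x^2+u_3y+u_4=0,\qquad x^4+z^2+w^2+u_1x^2+u_2=0 .
\]
So $w$ is a Du Val function of type $\mathrm F_4$, with $a=(0,0,0,t^2)$. Likewise $y$ is a Du Val function of type $\mathrm B_2$, with $a=(0,t^3)$.
\end{ex}

\subsection{Versality}
We need the equivariant versality theorem with a classifying map prescribed on a submanifold. For completeness, we include the standard proof.

\begin{lem}\label{lem:versal}
Let $S$ be a $\Cc$-slice and $T_0\subset T$ germs of complex manifolds. Let $\mathcal Y\to T$ be a flat germ with a fiberwise action of $\Cc$. Suppose that $\mathcal Y_{|T_0}\cong a_0^*S$ equivariantly over $T_0$, for some $a_0\colon T_0\to(\cfr,0)$. Then $a_0$ extends to $a\colon T\to(\cfr,0)$ with $\mathcal Y\cong a^*S$ equivariantly over $T$.
\end{lem}
\begin{proof}
By induction we may assume $T=T_0\times(\C,0)$, with coordinates $(\tau,v)$. Equivariant lifts of the $x_j$ embed $\mathcal Y$ in $\C^3\times T$. By flatness and averaging, the image has an invariant equation $\widetilde F$ with $\widetilde F(x,\tau,0)=F(x,a_0(\tau))$. Put
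\[
H(x,\tau,v,u)=\widetilde F(x,\tau,v)+F(x,u)-F(x,a_0(\tau)).
\]
By the preparation theorem and Nakayama's lemma, the $\partial H/\partial u_i=F_i$ generate the invariant germs modulo $(H,\partial_xH)$ as a module over $\Oc_{T\times\cfr}$. Applying this to $\partial_vH$ and averaging, we get an invariant vector field
\[
\partial_v+\sum b_i(\tau,v,u)\,\partial_{u_i}+\sum c_j(x,\tau,v,u)\,\partial_{x_j}
\]
tangent to $\{H=0\}$. Flowing to $v=0$ identifies $\{H=0\}$ with the pullback of $T_0\times S$ along a retraction $T\times\cfr\to T_0\times\cfr$. Now restrict to $u=a_0(\tau)$, where $H=\widetilde F$.
\end{proof}

For trivial $\Cc$, it follows that $t$ is a Du Val function precisely when $t^{-1}(0)$ is an $\mathrm{ADE}$ singularity.

\subsection{Neighboring singularities}\label{ss:neighbor}
Let $z\in\tfr$ and $u=\chi(z)$. Decompose the centralizer of $z$ into its center and its simple ideals, $\lfr=\zfr\oplus\lfr_1\oplus\dots\oplus\lfr_k$. Let $\cfr_i$ be the adjoint quotient of $\lfr_i$. There is a natural isomorphism
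\[
(\cfr,u)\cong(\zfr,z)\times(\cfr_1,0)\times\dots\times(\cfr_k,0).
\]
If $\pi_i$ denotes the projection to $\cfr_i$, then $(\Dfr,u)=\bigcup_i\pi_i^{-1}(\Dfr_i)$.

\begin{lem}\label{lem:neighbor}
Let $S$ be a $\Cc$-slice. The $\Cc$-orbits of singular points of $\sigma^{-1}(u)$ are in bijection with the ideals $\lfr_i$. If a point $y$ with stabilizer $\Cc_y$ corresponds to $\lfr_i$, then there are a $\Cc_y$-slice $S_i\subset\lfr_i$ and an equivariant isomorphism of germs $(S,y)\cong\pi_i^*S_i$ over $(\cfr,u)$.
\end{lem}
\begin{proof}
Let $y$ be a singular point. After conjugating $S$ and the action of $\Cc$, we may assume that $y=z+\sum n_j$ with $n_j\in\lfr_j$ nilpotent. By \ref{S1}, one $n_i$ is subregular and the others are regular. The centralizer of $z$ in $G_{\mathrm{ad}}$ is connected. Hence the index $i$ is well defined and constant on the orbit of $y$. For the same reason, $\Cc_y$ acts trivially on $\zfr$ and by inner automorphisms on each $\lfr_j$.

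Complete $n_j$ to an $\mathfrak{sl}_2$-triple inside the reductive algebra $\lfr_j^{\Cc_y}$, and let $S_j\subset\lfr_j$ be the associated slice. For $j\ne i$ it maps isomorphically onto $\cfr_j$. So $S'=\zfr\times\prod S_j$ has germ $\pi_i^*S_i$ at $y$.

Both $S$ and $S'$ are $\Cc_y$-stable, and their tangent spaces at $y$ are complements of $[\gfr,y]$. Choose a $\Cc_y$-stable complement $\mathfrak m$ of the centralizer of $y$ in $\gfr$. Then $(m,p)\mapsto\Ad(\exp m)p$ is an equivariant isomorphism of germs $\mathfrak m\times S'\to(\gfr,y)$. The projection to $S'$ restricts to an equivariant isomorphism $(S,y)\cong(S',y)$ over $\cfr$.

By \eqref{eq:R}, the Kodaira--Spencer map of $(S,y)$ is onto the $\Cc_y$-invariants. It factors through that of $S_i$, so $S_i$ is a $\Cc_y$-slice.

The germ of the critical set at $y$ has image $\pi_i^{-1}(\Dfr_i)$. As the critical set is finite over $\cfr$ with image $\Dfr$, every index $i$ occurs. Finally, the image of $d\sigma_y$ is the hyperplane $\{w\mid F_w(y)=0\}$. By \ref{S2} for $S_i$, this hyperplane depends only on $i$. Since $F_r=1$, so do the numbers $F_j(y)$. These determine the $\Cc$-orbit of $y$, by \eqref{eq:R}.
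\end{proof}

\section{Affine Springer fibers}\label{s:springer}

\subsection{Regular elements and covariants}\label{ss:kostant}
We recall some results of Kostant \cite{Kos}. The map $\chi$ has a section with values in the set $\gfr^{\mathrm{reg}}$ of regular elements. The action map $G\times\gfr^{\mathrm{reg}}\to\gfr^{\mathrm{reg}}\times_\cfr\gfr^{\mathrm{reg}}$ is smooth and surjective. If $\Phi$ is regular, then $\ker d\chi_\Phi=[\gfr,\Phi]$, and the gradients $\nabla p_i(\Phi)$ form a basis of the centralizer of $\Phi$.

A \emph{covariant} is a $G$-equivariant polynomial map $\xi\colon\gfr\to\gfr$. The covariants form a free $\C[\cfr]$-module with basis $\nabla p_1,\dots,\nabla p_r$. Restriction to $\tfr$ identifies them with the $W$-invariant polynomial vector fields on $\tfr$ \cite{Sol}. A vector field on $\cfr$ lifts to $\tfr$ if and only if it is tangent to $\Dfr$, as one checks in codimension one. So the vector fields $\bar\xi=d\chi(\xi)$, for $\xi$ a covariant, are exactly the polynomial vector fields on $\cfr$ tangent to $\Dfr$.

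\subsection{Definition and descent}\label{ss:def}
Let $a\colon(\C,0)\to\cfr$ be a germ not contained in $\Dfr$. We do not assume $a(0)=0$ here. A \emph{regular lift} of $a$ is an element $\gamma\in\gfr(\Oc)$ with $\chi(\gamma)=a$ and $\gamma(0)$ regular. By Section \ref{ss:kostant}, regular lifts exist and are unique up to $G(\Oc)$-conjugation. This remains true locally in holomorphic parameters. Put
\[
\Gr_\gamma=\{gG(\Oc)\in\Gr_G\mid\Ad(g^{-1})\gamma\in\gfr(\Oc)\},
\]
with its reduced structure. The condition says that $\gamma$ preserves the lattice $gV(\Oc)$. Working with convergent series loses no generality, since $\Gr_\gamma$ depends only on a finite jet of $a$ \cite[\S3.5]{Ngo}.

A point of $\Gr_\gamma$ is \emph{regular} if $\Ad(g^{-1})\gamma$ is regular at $t=0$. Let $Z_\gamma$ be the centralizer of $\gamma$, which is a torus over $K$. We use the following facts, see \cite{KL}, \cite[\S3 and \S4.16]{Ngo} and the exposition in \cite[\S2]{Yun}.
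\begin{itemize}
\item $\Gr_\gamma$ is a locally finite union of projective varieties. It is connected if $a(0)=0$.
\item The regular points form a dense open subset.
\item $Z_\gamma(K)/Z_\gamma(\Oc)$ is a commutative group, locally of finite type and with affine identity component. It acts on $\Gr_\gamma$, and simply transitively on the regular points.
\end{itemize}

\begin{dfn}
The \emph{affine Springer fiber} $\Spr_a$ is the connected component of the base point in $\Gr_\gamma$. Let $P_a\subset Z_\gamma(K)/Z_\gamma(\Oc)$ be its stabilizer. Using the base point, we identify $P_a$ with the regular locus of $\Spr_a$. We write $\SPR_a$ for the pair $(\Spr_a,P_a)$. An isomorphism of such pairs is an isomorphism of varieties which matches the regular loci and is compatible with the actions.
\end{dfn}

The next lemma is the descent of Kazhdan and Lusztig \cite[\S5]{KL}.

\begin{lem}\label{lem:descent}
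Let $a(0)=u$, and use the notation of Section \ref{ss:neighbor}. Then $\SPR_a\cong\prod_i\SPR_{\pi_i\circ a}$.
\end{lem}
\begin{proof}
For nilpotent $n\in\lfr$, the element $z+n$ is regular in $\gfr$ if and only if $n$ is regular in $\lfr$. So we may take $\gamma=\gamma_\zfr+\sum\gamma_i$, where $\gamma_\zfr\in\zfr(\Oc)$, $\gamma_\zfr(0)=z$, and $\gamma_i$ is a regular lift of $\pi_i\circ a$.

On each quotient $t^{-n}V(\Oc)/t^nV(\Oc)$, the semisimple part of $\gamma$ is $z$. Hence every $\gamma$-stable lattice is $z$-stable. This means $\Gr_\gamma\subset\Gr_L$, where $L\subset G$ is the centralizer of $z$. The derived group of $L$ is the product of the simply connected groups $L_i$ with Lie algebras $\lfr_i$. So the reduced neutral component of $\Gr_L$ is $\prod\Gr_{L_i}$, and $\Spr_a=\prod\Spr_{\pi_i\circ a}$. The regular loci correspond by the first sentence, and the actions are given by left multiplication on both sides.
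\end{proof}

\begin{lem}\label{lem:smooth}
If $a(0)=0$ and $X_a$ is smooth, then $\Spr_a$ is a point.
\end{lem}
\begin{proof}
By \ref{S2} we have $dF=du_r$ at the origin. So smoothness means that $u_r\circ a$ has a simple zero. Also by \ref{S2} and invariance, $dp_r$ vanishes at $e$. It therefore vanishes on the closure of the subregular orbit, which consists of all non-regular nilpotent elements. It follows that $\Phi(0)$ is regular for every $\Phi\in\gfr(\Oc)$ with $\chi(\Phi)=a$. Thus $\Spr_a=P_a$. Its irreducible components are both projective and affine, and it is connected.
\end{proof}

\subsection{Independence of the presentation}
The germ $a$ in a presentation of $(X,t)$ is not unique. We show that this ambiguity is harmless.

\begin{prop}\label{p:presentation}
Let $(S,a)$ and $(S',a')$ be presentations of the same pair $(X,t)$. Then $\SPR_a\cong\SPR_{a'}$.
\end{prop}
\begin{proof}
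Apply Lemma \ref{lem:versal} to the slice $S'$, the family $\C\times S\to\C\times\cfr$ and the graph of $a$. We obtain $\theta\colon(\C\times\cfr,0)\to(\cfr',0)$ with
\[
\theta(t,a(t))=a'(t),\qquad\C\times S\cong\theta^*S' .
\]
Both Kodaira--Spencer maps are isomorphisms onto the invariants. Hence $(t,u)\mapsto(t,\theta(t,u))$ is an isomorphism of germs. It preserves the number of singular points in the fibers. In particular, it maps $\C\times\Dfr$ onto $\C\times\Dfr'$.

We lift $\theta$ to the Cartan subalgebras. Remove the root hyperplanes from a small ball in $\C\times\tfr$. The fundamental group of the complement is normally generated by meridians. Their images in $\cfr'\setminus\Dfr'$ are squares of meridians, which have trivial monodromy in $\tfr'$. So $\theta$ lifts on the complement, and by Riemann's extension theorem we get a lift $\Theta\colon(\C\times\tfr,0)\to(\tfr',0)$. The same applies to the inverse. Hence $(t,\lambda)\mapsto(t,\Theta(t,\lambda))$ is an isomorphism of germs, and
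\[
\Theta(t,w\lambda)=\omega(w)\Theta(t,\lambda)
\]
for an isomorphism $\omega\colon W\to W'$.

The linear map $A=\partial_\lambda\Theta(0,0)$ conjugates $w$ to $\omega(w)$. So $\gfr$ and $\gfr'$ have the same Coxeter type. Since $Y\cong Y'$, they have the same Dynkin type by \ref{S3}. By the last part of \ref{S3}, $\omega$ respects the distinction between long and short roots. A multiple of $A$ is an isometry for the Killing forms, and this multiple then maps roots to roots. It is therefore induced by an isomorphism $\gfr\cong\gfr'$. We identify $\gfr$ with $\gfr'$ in this way, so that $\omega=\mathrm{id}$.

Now $\Theta$ is $W$-equivariant, and hence $\Theta(t,\lambda)=\sum c_i(t,\chi(\lambda))\nabla p_i(\lambda)$ with holomorphic $c_i$. For a regular lift $\gamma$ of $a$, put
\[
\gamma'=\sum c_i(t,a(t))\,\nabla p_i(\gamma)\in\gfr(\Oc).
\]
Then $\chi(\gamma')=a'$. Moreover, the inverse of $\Theta$ expresses $\gamma$ in the same way as an $\Oc$-linear combination of the $\nabla p_i(\gamma')$. Both statements can be checked for $t\neq0$, where $\gamma(t)$ is conjugate into $\tfr$. By equivariance of the $\nabla p_i$, the elements $\gamma$ and $\gamma'$ have the same centralizer, $\gamma'(0)$ is regular, and $\Gr_\gamma=\Gr_{\gamma'}$.
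\end{proof}

We may thus write $\SPR(X,t)$ for the isomorphism class of $\SPR_a$. Lemmas \ref{lem:neighbor}, \ref{lem:descent} and \ref{lem:smooth} combine to give the following.

\begin{cor}\label{cor:local}
Let $S$ be a $\Cc$-slice and $a\colon(\C,0)\to\cfr$ any germ not contained in $\Dfr$. At each singular point $y$ of the threefold $a^*S$ over $t=0$, the coordinate $t$ is a Du Val function for the group $\Cc_y$, and
\[
\SPR_a\cong\prod_y\SPR\big((a^*S,y),t\big).
\]
Here $y$ runs through representatives of the $\Cc$-orbits of such points. \qed
\end{cor}

\section{Changing the Du Val function}\label{s:flow}

\subsection{Derivatives of covariants}\label{ss:cov}
Let $\xi$ be a covariant. Its derivative at $\Phi\in\gfr$ is an endomorphism $d\xi_\Phi$ of $\gfr$, which depends equivariantly on $\Phi$. Differentiating the equivariance of $\xi$ and the identity $[\xi(\Phi),\Phi]=0$ gives
\begin{equation}\label{eq:commute}
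d\xi_\Phi([q,\Phi])=[q,\xi(\Phi)]=[d\xi_\Phi(q),\Phi]\qquad\text{for all }q\in\gfr .
\end{equation}
In particular, $d\xi_\Phi$ preserves $\ker d\chi_\Phi$ for regular $\Phi$. Along a Kostant section it thus induces a polynomial endomorphism $N_\xi$ of the tangent bundle of $\cfr$. By equivariance and continuity,
\begin{equation}\label{eq:N}
d\chi_\Phi\circ d\xi_\Phi=N_\xi(\chi(\Phi))\circ d\chi_\Phi\qquad\text{for all }\Phi\in\gfr .
\end{equation}

A $\Cc$-slice provides a second supply of such endomorphisms. By \eqref{eq:R}, for $\phi\in\Rc$ and a vector field $w$ on $\cfr$ there is a unique vector field $\phi*w$ with
\[
F_{\phi*w}=\phi\,F_w\quad\text{in }\Rc .
\]
The two constructions agree modulo vector fields tangent to $\Dfr$.

\begin{prop}\label{p:key}
There are covariants $\xi_1,\dots,\xi_r$ such that $N_{\xi_i}w-F_i*w$ is tangent to $\Dfr$ for every vector field $w$. Moreover, $F*w$ is tangent to $\Dfr$.
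\end{prop}
\begin{proof}
Let $\lambda$ be a general point of a root hyperplane $\ker\alpha$, let $u=\chi(\lambda)$, and let $y$ be a critical point of $\sigma$ over $u$. Lemma \ref{lem:neighbor} applies with $\lfr=\zfr\oplus\mathfrak{sl}_2$ and gives
\[
T_u\Dfr=\operatorname{im}d\sigma_y=\{w\mid F_w(y)=0\}.
\]
So a vector field $w$ is tangent to $\Dfr$ if and only if $F_w(y)=0$ for all such $y$. Since $F(y)=0$, the second claim follows.

Near $u$, we use the coordinates $v=\alpha^2$ and linear coordinates on $\ker\alpha$. Let $\xi$ be a covariant. The function $\alpha(\xi)$ on $\tfr$ is odd under the reflection in $\alpha$. Hence $\nu_\alpha=\alpha(\xi)/\alpha$ is a polynomial in our coordinates. Away from $\Dfr$, the endomorphism $N_\xi$ is the derivative of $\xi_{|\tfr}$. Therefore
\[
dv(N_\xi w)=2\alpha\cdot w(\alpha\nu_\alpha)=\nu_\alpha\,dv(w)+2v\,w(\nu_\alpha).
\]
Thus $N_\xi$ acts on the normal line $T_u\cfr/T_u\Dfr$ by the scalar $\nu_\alpha(\lambda)$. Equivalently,
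\[
F_{N_\xi w}(y)=\nu_\alpha(\lambda)\,F_w(y).
\]
Define $\nu(\xi)=F_{N_\xi(\partial/\partial u_r)}\in\Rc$. Since $F_r=1$, we get $\nu(\xi)(y)=\nu_\alpha(\lambda)$. So $N_\xi w-\nu(\xi)*w$ is tangent to $\Dfr$ for all $w$. It remains to show that each $F_i$ lies in the image of the linear map $\nu$.

Grade $\Rc$ by $\deg u_i=d_i$ and $\deg F_i=h-d_i$. If $\xi$ is homogeneous of degree $m$, then by \eqref{eq:N} the $(i,j)$ entry of $N_\xi$ has degree $d_i-d_j+m-1$. So $\nu(\xi)$ has degree $m-1$. The covariants are free on generators of degrees $d_i-1$. The module $\Rc$ is free on generators of degrees $h-d_i$, and by the duality of exponents these are the numbers $d_i-2$ in reverse order. Hence the covariants of degree $m$ form a space of the same dimension as $\Rc_{m-1}$.

Suppose that $\nu(\xi)=0$. Then $\alpha^2$ divides $\alpha(\xi)$ for every root $\alpha$. By the theorem of Solomon and Terao, the polynomial vector fields on $\tfr$ with this property form a free $\C[\tfr]$-module with generators of degree $h$; see \cite[Theorem 1.4]{ST} or \cite[Theorem 1.1]{Ter}. So $\nu$ is injective, and hence bijective, in each degree $m<h$. As $\deg F_i\le h-2$, this finishes the proof.
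\end{proof}

\subsection{The evolution equation}
A \emph{variable covariant} is a finite linear combination of covariants with coefficients in $\C\{s,t\}$. We extend $d\xi$, $N_\xi$ and $\bar\xi$ linearly over $\C\{s,t\}$.

\begin{prop}\label{p:pde}
Let $S$ be a $\Cc$-slice and $a\colon(\C^2,0)\to(\cfr,0)$ a germ in the variables $(s,t)$. Suppose that the germ $a^*S$ is equivariantly trivial as a family of threefolds over the $s$-line. Then there are variable covariants $\xi,\eta$ such that
\begin{equation}\label{eq:base}
\partial_sa=N_\xi(a)\,\partial_ta+\bar\eta(a).
\end{equation}
\end{prop}
\begin{proof}
The trivialization lifts $\partial_s$ to an invariant vector field on $a^*S$. Extend it to an invariant vector field $\partial_s-k\,\partial_t+\sum v_j\partial_{x_j}$ on $\C^3\times\C^2$. Applied to the equation $F(x,a(s,t))$, it gives
\[
F_{\partial_sa}\equiv k\,F_{\partial_ta}+m\,F\pmod{\partial_xF}
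\]
with invariant germs $k,m$. This is an identity in $\Rc\otimes_{\C[\cfr]}\C\{s,t\}$. By \eqref{eq:R}, in this ring we have $k=\sum k_iF_i$ and $m=\sum m_iF_i$ with $k_i,m_i\in\C\{s,t\}$. Hence
\[
\partial_sa=\sum k_i\,F_i*\partial_ta+\sum m_i\,F*\partial_{u_i}
\]
along $a$. Put $\xi=\sum k_i\xi_i$. By Proposition \ref{p:key}, the difference $\partial_sa-N_\xi(a)\partial_ta$ is a $\C\{s,t\}$-linear combination of vector fields tangent to $\Dfr$, evaluated along $a$. By Section \ref{ss:kostant}, it has the form $\bar\eta(a)$.
\end{proof}

\begin{ex}\label{ex:2}
In Example \ref{ex:1}, consider the functions $t=w-sy$. With $\tilde y=y+s^2/3$, the equation of $X$ becomes
\[
x^4+\tilde y^3+z^2+\big(2st-\tfrac13s^4\big)\tilde y+\big(t^2-\tfrac23s^3t+\tfrac2{27}s^6\big)=0 .
\]
The two brackets are the components $u_3,u_4$ of a map $a(s,t)$ of type $\mathrm F_4$. One checks that $\partial_sa=(\tilde y-\tfrac13s^2)*\partial_ta$.

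For $s\ne0$, the curve $a(s,\cdot)$ meets $\Dfr$ at $t=0$ and at $t=\frac4{27}s^3$. Both fibers have type $\mathrm B_2$, but the threefold is smooth along the second one. So both the branch locus of the cameral curve and the relevant Lie algebra jump at $s=0$.
\end{ex}

We now lift \eqref{eq:base}. For functions $\Phi(s,t)\in\gfr$ and $g(s,t)\in G$, define
\begin{align*}
\Ev(\Phi)&=\partial_s\Phi-d\xi_\Phi(\partial_t\Phi)-\eta(\Phi),\\
\epsilon_\Phi(g)&=(\partial_sg)g^{-1}-d\xi_\Phi\big((\partial_tg)g^{-1}\big).
\end{align*}
By \eqref{eq:N}, if $\Ev(\Phi)=0$, then $\chi(\Phi)$ solves \eqref{eq:base}.

\begin{lem}\label{lem:gauge}
If $\gamma=\Ad(g)\Phi$ and $k(s,t)\in G$, then
\begin{align}
\Ev(\gamma)&=\Ad(g)\Ev(\Phi)+[\epsilon_\gamma(g),\gamma],\label{eq:g1}\\
\epsilon_\gamma(gk)&=\epsilon_\gamma(g)+\Ad(g)\epsilon_\Phi(k).\label{eq:g2}
\end{align}
\end{lem}
\begin{proof}
For $\partial\in\{\partial_s,\partial_t\}$ we have $\partial\gamma=\Ad(g)\partial\Phi+[(\partial g)g^{-1},\gamma]$. Also $d\xi_\gamma\circ\Ad(g)=\Ad(g)\circ d\xi_\Phi$. Together with \eqref{eq:commute}, this gives \eqref{eq:g1}. Equation \eqref{eq:g2} follows from the Leibniz rule.
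\end{proof}

The equations $\Ev(\Phi)=0$ and, for given $\Phi$, $\epsilon_\Phi(g)=0$ are holomorphic first order systems solved for the $s$-derivative. The Cauchy--Kovalevskaya theorem provides unique local solutions, depending holomorphically on parameters. By uniqueness these glue. So initial data at $s=s_0$ that are holomorphic near a compact set $Q$ have a unique solution near $\{s_0\}\times Q$.

\subsection{The flow on affine Springer fibers}
We write $a_s=a(s,\cdot)$, and similarly for other functions of $(s,t)$.

\begin{thm}\label{thm:flow}
Let $a(s,t)$ solve \eqref{eq:base} near $(0,0)$, and suppose that $a_0$ is not contained in $\Dfr$. Assume:
\begin{equation}\label{eq:hyp}
\begin{gathered}
\text{for all $(s,t_0)$ near $(0,0)$ with $t_0\ne0$, the affine Springer fiber}\\
\text{of the germ of $a_s$ at $t_0$ is a point.}
\end{gathered}
\end{equation}
Then the germs at $t=0$ satisfy $\SPR_{a_s}\cong\SPR_{a_0}$ for all small $s$.
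\end{thm}

We first set up the proof. Let $\gamma$ be the solution of $\Ev(\gamma)=0$ whose initial value $\gamma_0$ is a regular lift of $a_0$. By uniqueness for \eqref{eq:base}, we have $\chi(\gamma)=a$. Choose discs $B$ in the $s$-line and $D$ in the $t$-line, centered at $0$. We take them so small that no $a_s$ with $s\in B$ lies in $\Dfr$, and that near $\overline B\times\overline D$ all data are holomorphic, $\gamma$ is regular and \eqref{eq:hyp} holds. We realize $\Spr_{a_s}$ inside $\Gr_{\gamma_s}$.

Fix $s_0\in B$ and $p\in\Gr_{\gamma_{s_0}}$. Represent $p$ by some $g^0\in G(\C[t,t^{-1}])$. Let $g$ be the solution of $\epsilon_\gamma(g)=0$ near $\{s_0\}\times\partial D$ with initial value $g^0$. We make two observations.
\begin{enumerate}[label=(\alph*)]
\item\label{obs:a} The function $\Phi=\Ad(g^{-1})\gamma$ extends holomorphically to a neighborhood of $\{s_0\}\times\overline D$. Indeed, $\Ev(\Phi)=0$ by \eqref{eq:g1}, and the initial value of $\Phi$ is holomorphic near $\overline D$.
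\item\label{obs:b} If $\tilde g$ arises from another representative of $p$, then $k=g^{-1}\tilde g$ extends to a holomorphic $G$-valued map near $\{s_0\}\times\overline D$. Indeed, $\epsilon_\Phi(k)=0$ by \eqref{eq:g2}, and the initial value of $k$ lies in $G(\C[t])$.
\end{enumerate}
Both also hold with holomorphic parameters. Call $p$ \emph{good} if $t^ng$ extends holomorphically to a neighborhood of $\{s_0\}\times\overline D$ for some $n$, as a function with values in $\mathrm{End}(V)$. By \ref{obs:b}, this does not depend on $g^0$.

\begin{lem}\label{lem:good}
Every point of $\Spr_{a_{s_0}}$ is good.
\end{lem}
\begin{proof}
The base point is good, with $g=1$. Every point is joined to it by a finite chain of projective curves. So let $Z\to\Spr_{a_{s_0}}$ be a morphism from a compact connected Riemann surface, and suppose that some $z_0\in Z$ has good image. We show that every $z\in Z$ has good image.

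Cover $Z$ by finitely many discs $Z_i$ such that near $\overline Z_i$ there are representatives in $G(\C[t,t^{-1}])$ depending holomorphically on $z$. This is possible because translates of the big cell cover $\Gr_G$. The corresponding solutions $g_i$ are defined on $U\times Z_i\times\Omega$, where $U$ is a small disc around $s_0$ and $\Omega$ is a thin annulus around $\partial D$. Put $D'=D\cup\Omega$. After shrinking $U$ and $\Omega$, observations \ref{obs:a} and \ref{obs:b} show that
\[
\Phi_i=\Ad(g_i^{-1})\gamma\qquad\text{and}\qquad k_{ij}=g_i^{-1}g_j
\]
are holomorphic for all $t\in D'$. We may also assume that for $z=z_0$ and all $s\in U$, the solution is meromorphic on $D'$ with no pole outside $0$.

Fix $s\in U$. The cocycle $k_{ij}$ defines a vector bundle $\mathcal E$ on $Z\times D'$ with fiber $V$, and the $g_i$ trivialize it over $Z\times\Omega$. By Grauert's theorem, its direct image on $D'$ is coherent. The direct image is torsion free, hence free. As $Z$ is compact and connected, over $\Omega$ it is identified with $V\otimes\Oc_\Omega$. A basis of the direct image therefore gives holomorphic maps $\beta_i\colon Z_i\times D'\to\mathrm{End}(V)$ with
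\[
g_i(z,t)\,\beta_i(z,t)=m(t)\qquad\text{for }t\in\Omega,
\]
where $m(t)$ is invertible and independent of $z$ and $i$.

Evaluating at $z_0$ shows that $m$ is meromorphic on $D'$. Since $\det g_i=1$, the function $\det\beta_i=\det m$ does not depend on $z$. Hence $g_i=m\beta_i^{-1}$ is meromorphic in $t\in D'$, and its polar divisor is bounded independently of $z$.

Let $t_0\in D'$ be non-zero. The germs of the $g_i$ at $t_0$ define a holomorphic map from $Z$ to the affine Grassmannian at $t_0$. As the $\Phi_i$ are holomorphic, its image consists of $\gamma_s$-stable lattices. It sends $z_0$ to the base point, so by \eqref{eq:hyp} it is constant. Thus $g_i$ has no pole at $t_0$.

We have shown that for each $s\in U$ and $z\in Z_i$, the function $g_i(s,z,\cdot)$ is holomorphic on $D'$ except for a pole at $0$. Fix $z$. The Laurent coefficients are holomorphic in $s$, because they are integrals over $\partial D$. For some $n$, the pole has order at most $n$ for uncountably many $s$, and hence for all $s\in U$. So the image of $z$ is good.
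\end{proof}

The time of existence in this lemma depends on the point, and $\Spr_{a_s}$ may have infinitely many components. We obtain a global flow from properness.

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Let $\mathbb G_n$ be the Grassmannian of half-dimensional subspaces of $t^{-n}V(\Oc)/t^nV(\Oc)$. Then $\Gr_n=\Gr_G\cap\mathbb G_n$ is a projective variety, and
\[
\mathcal S_n=\{(s,p)\in B\times\Gr_n\mid p\in\Gr_{\gamma_s}\}
\]
is a closed analytic subset of $B\times\Gr_n$.

\smallskip\noindent\underline{A vector field:}
Let $(s,gG(\Oc))\in\mathcal S_n$ and $\Lambda=gV(\Oc)$. The element $d\xi_\gamma((\partial_tg)g^{-1})\in\gfr(K)$ has a pole of order at most $2n+1$. It induces a linear map $\Lambda\to V(K)/\Lambda$, which is a tangent vector to $\mathbb G_{3n+1}$ at $\Lambda$.

Replacing $g$ by $gk$ with $k\in G(\Oc)$ changes this element by $\Ad(g)\,d\xi_\Phi((\partial_tk)k^{-1})$, where $\Phi=\Ad(g^{-1})\gamma_s$. Because $\Phi\in\gfr(\Oc)$, the change preserves $\Lambda$. So the tangent vector is well defined. Adding $\partial_s$, we get a holomorphic section $\vf$ of the tangent bundle of $B\times\mathbb G_{3n+1}$ along $\mathcal S_n$. These sections are compatible as $n$ grows. A holomorphic curve $s\mapsto(s,g_sG(\Oc))$ in $\mathcal S_n$ is an integral curve of $\vf$ if and only if
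\begin{equation}\label{eq:integral}
\epsilon_\gamma(g)\in\Ad(g)\gfr(\Oc)\qquad\text{for all }s .
\end{equation}

\smallskip\noindent\underline{The isomorphism:}
Let $\mathcal I_n\subset\mathcal S_n$ be the smallest closed analytic subset containing all local integral curves that lie in $\mathcal S_n$. Consider the points of $\mathcal I_n$ at which $\vf$ lies in the Zariski tangent space of $\mathcal I_n$. They form a closed analytic subset which contains these curves. So $\vf$ is a holomorphic vector field on the reduced complex space $\mathcal I_n$. It lifts $\partial_s$, and $\mathcal I_n\to B$ is proper. Hence its flow trivializes $\mathcal I_n$ over the whole disc $B$. These trivializations are compatible as $n$ grows.

By Lemma \ref{lem:good} and observation \ref{obs:a}, every point of $\Spr_{a_s}$, for any $s\in B$, lies on a local integral curve in some $\mathcal S_n$. An irreducible variety is not a countable union of proper closed subvarieties. So each irreducible component of $\Spr_{a_s}$ lies in a single $\mathcal I_n$.

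The flow fixes the base point and preserves connectedness. It therefore gives a bijection $\psi_s\colon\Spr_{a_0}\to\Spr_{a_s}$. Both $\psi_s$ and its inverse are holomorphic on every finite union of components. These unions are projective, so $\psi_s$ is an isomorphism of varieties.

\smallskip\noindent\underline{Equivariance:}
Let $j\in P_{a_0}$ and $p\in\Spr_{a_0}$. The set $B_j$ of $s\in B$ for which $\psi_s(j)$ is regular has discrete complement, so it is connected. Locally on $B_j$, represent $\psi_s(p)$ by $g(s,t)$, and $\psi_s(j)$ by an element $\jmath(s,t)$ centralizing $\gamma$. The latter is possible by uniqueness of regular lifts.

By \eqref{eq:g1}, $\epsilon_\gamma(\jmath)$ commutes with $\gamma$. It is therefore fixed by $\Ad(\jmath)$, and \eqref{eq:integral} shows that it lies in $\gfr(\Oc)$. As $\gamma$ is regular, $\epsilon_\gamma(\jmath)$ is an $\Oc$-linear combination of the elements
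\[
\nabla p_i(\gamma)=\Ad(\jmath g)\,\nabla p_i\big(\Ad(g^{-1})\gamma\big)\in\Ad(\jmath g)\gfr(\Oc).
\]
Now \eqref{eq:g2} shows that $\jmath g$ satisfies \eqref{eq:integral}. By uniqueness of integral curves,
\[
\psi_s(jp)=\psi_s(j)\,\psi_s(p)\qquad\text{for all }s\in B_j .
\]

For fixed $s$, the set $\Gamma=P_{a_0}\cap\psi_s^{-1}(P_{a_s})$ is thus closed under multiplication. It is open and dense in the group $P_{a_0}$, so $\Gamma\supset\Gamma\cdot\Gamma=P_{a_0}$. Exchanging the roles of $0$ and $s$, we find $\psi_s(P_{a_0})=P_{a_s}$. Hence $\psi_s$ is an isomorphism of pairs.
\end{proof}

\subsection{Pencils of Du Val functions}
We can now prove the main result. By \ref{S4}, it contains Theorem \ref{thm:A}.

\begin{thm}\label{thm:main}
Let $X$ be a threefold germ with at most an isolated singularity and with an action of a finite group $\Cc$. For any two Du Val functions $t,t'$ on $X$, we have $\SPR(X,t)\cong\SPR(X,t')$.
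\end{thm}
\begin{proof}
By Lemma \ref{lem:smooth} we may assume that $X$ is singular. Put $t_s=(1-s)t+st'$. Let $B^\circ\subset\C$ be the set of $s$ for which $t_s$ is a Du Val function. It contains $0$ and $1$. We show that $B^\circ$ is open and connected, and that $\SPR(X,t_s)$ is locally constant on it.

\smallskip\noindent\underline{Local constancy:}
Let $s_0\in B^\circ$, and choose a presentation of $(X,t_{s_0})$ with slice $S$. The map $X\times(\C,s_0)\to\C^2$, $(p,s)\mapsto(s,t_s(p))$, is flat, since its source is Cohen--Macaulay and its central fiber is a surface. By Lemma \ref{lem:versal}, it is equivariantly isomorphic to $a^*S$ for a germ $a(s,t)$ extending the given presentation. By Proposition \ref{p:pde}, $a$ solves an equation \eqref{eq:base}.

The critical set of $\sigma$ is finite over $\cfr$, with $e$ as its only point over $0$. So for $(s,t)$ near $(s_0,0)$, all singular points of the fibers of $a^*S$ lie in the domain of this isomorphism. Hence, over a fixed small disc in the $t$-line, the threefold $a_s^*S$ has exactly one singular point. This point is fixed by $\Cc$ and lies over $t=0$. The germ there, with its function $t$, is $(X,t_s)$.

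Corollary \ref{cor:local}, applied at $t=0$, shows that $s\in B^\circ$ and $\SPR_{a_s}\cong\SPR(X,t_s)$. Applied at $t_0\ne0$, it gives \eqref{eq:hyp}. By Theorem \ref{thm:flow}, $\SPR(X,t_s)$ is constant near $s_0$.

\smallskip\noindent\underline{Connectedness:}
Put $Y_s=t_s^{-1}(0)$. For an $\mathrm{ADE}$ singularity $Y'$, let $B_{Y'}$ be the set of $s\in\C$ with $Y_s\cong Y'$, disregarding the group action. By finite determinacy, this condition is equivalent to
\[
\Oc_X/\big((t_s)+\mathfrak m_X^k\big)\cong\Oc_{Y'}/\mathfrak m_{Y'}^k
\]
for some large $k$ depending only on $Y'$. So $B_{Y'}$ is constructible, hence finite or cofinite. The uncountable set $B^\circ$ is covered by countably many $B_{Y'}$. Fix $Y'$ for which $B_{Y'}$ is cofinite.

Near a point of $B_{Y'}$, the family $(Y_s)$ is induced from the simply-laced slice of type $Y'$. By Lemma \ref{lem:neighbor}, only the central fiber of that slice has a singularity of type $Y'$. So the classifying map is constant, and the family is locally trivial. Averaging a lift of $\partial_s$ over $\Cc$ makes the trivialization equivariant.

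Thus the $Y_s$ with $s\in B_{Y'}$ are all equivariantly isomorphic. Since $B_{Y'}$ meets $B^\circ$, they are isomorphic to the central fiber of a $\Cc$-slice. Lemma \ref{lem:versal}, with $T_0$ a point, now gives $B_{Y'}\subset B^\circ$. So $B^\circ$ is cofinite, and in particular connected.
\end{proof}

From now on we write $\SPR(X)=(\Spr(X),P(X))$, the action of $\Cc$ being understood.

\section{Singular Hitchin fibers and exceptional isomorphisms}\label{s:appl}

\subsection{Hitchin fibers and Calabi--Yau threefolds}
Let $\Sigma$ be a compact Riemann surface of genus at least two, with a theta characteristic $L$. Let $H$ be a connected group with Lie algebra $\gfr$, and let $S$ carry the action of \ref{S4}. A point $b$ of the Hitchin base is a section of $K_\Sigma\times_{\C^*}\cfr$. Pulling back $L\times_{\C^*}S$ along $b$ gives the Calabi--Yau threefold $X_b\to\Sigma$ of \cite[\S4.1]{BDW}.

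Let $\mathcal M_b$ be the stack of $H$-Higgs bundles with characteristic polynomial $b$. The Prym stack $\mathcal P_b$ of torsors under the regular centralizer acts on it \cite{DG,Ngo}. Assume that the cameral curve of $b$ is reduced, that is, $b$ is not contained in the discriminant. Then $X_b$ has finitely many singular points. We regard each germ $(X_b,y)$ with the action of $\Cc_y$.

\begin{thm}\label{thm:hitchin}
Let $y$ run through representatives of the $\Cc$-orbits of singular points of $X_b$. There are a homomorphism $\prod_yP(X_b,y)\to\mathcal P_b$ and a $\mathcal P_b$-equivariant universal homeomorphism
\[
\mathcal P_b\times^{\prod_yP(X_b,y)}\prod_y\Spr(X_b,y)\longrightarrow\mathcal M_b .
\]
\end{thm}
\begin{proof}
Let $v$ run through the points of $\Sigma$ where $b$ meets the discriminant. A local coordinate and a trivialization of $L$ turn $b$ into a germ $a_v$, and $X_b$ into $a_v^*S$. Let $M_v$ and $Q_v$ be the analogues of $\Gr_\gamma$ and $Z_\gamma(K)/Z_\gamma(\Oc)$ for the group $H$ and the germ $a_v$. The product formula states that gluing defines a universal homeomorphism
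\[
\mathcal P_b\times^{\prod_vQ_v}\prod_vM_v\longrightarrow\mathcal M_b .
\]
This is \cite[Proposition 4.15.1]{Ngo} for anisotropic $b$, and it is proved in \cite{BC} in general.

The neutral component of $\Gr_H$ is $\Gr_G$, so $\Spr_{a_v}$ is the component of the base point in $M_v$. The group $Q_v$ acts simply transitively on the dense regular locus. Hence it permutes the connected components transitively, with stabilizer $P_{a_v}$. We may therefore replace $(M_v,Q_v)$ by $\SPR_{a_v}$. Now apply Corollary \ref{cor:local} and Theorem \ref{thm:main}.
\end{proof}

\subsection{Isomorphisms between different types}
For $G=SL_n$ and $a(0)=0$, the threefold $X_a$ is $\{yz=f(x,t)\}$ with $f=\det(x-\gamma)$. The variety $\Spr_a$ is the Jacobian factor of the curve $f=0$ \cite{Lau}. Every reduced plane curve singularity arises in this way. For a general group and $a=(0,\dots,0,t^k)$, the threefold is $\{f_\Delta(x)+t^k=0\}$, where $f_\Delta$ is the equation of $Y$.

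\begin{cor}\label{cor:iso}\hfill
\begin{enumerate}[label=\roman*)]
\item Let $G$ be simply-laced and $X_a$ singular. If the quadratic part of the equation of $X_a$ has rank at least two, then $\Spr_a$ is the Jacobian factor of a plane curve singularity. For $\Spr(\Delta,\frac2h)$, this curve is the simple singularity of type $\Delta$.
\item In each row of the following table, the two affine Springer fibers are isomorphic.
\end{enumerate}
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lllc}
\toprule
threefold & first fiber & second fiber & dimension\\ \midrule
$x^2+y^3+z^4+w^5$ & $\Spr(\mathrm E_8,\frac4{30})$ & $\Spr(\mathrm E_6,\frac5{12})$ & $12$\\
$x^2+y^3+z^3+w^5$ & $\Spr(\mathrm E_8,\frac3{30})$ & $\Spr(\mathrm D_4,\frac56)$ & $8$\\
$x^2+y^3+z^3+w^4$ & $\Spr(\mathrm E_6,\frac3{12})$ & $\Spr(\mathrm D_4,\frac46)$ & $7$\\
Example \ref{ex:1} & $\Spr(\mathrm F_4,\frac2{12})$ & $\Spr(\mathrm B_2,\frac34)$ & $2$\\
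\bottomrule
\end{tabular}
\end{center}
\end{cor}
\begin{proof}
In i), the splitting lemma gives $X_a\cong\{yz=f\}$ for a function $f$ of two variables with an isolated singularity. For $f_\Delta+t^2$, the curve $f=0$ is simple of type $\Delta$. In ii), use the Du Val functions $z$ and $w$ in the first three rows, and those of Example \ref{ex:1} in the last. In each case apply Theorem \ref{thm:main}. The dimensions follow from \eqref{eq:bez} below.
\end{proof}

The theorem is not restricted to homogeneous cases. For instance, one may add arbitrary terms of higher weight to \eqref{eq:2345}. Then $z$ and $w$ remain Du Val functions of types $\mathrm E_8$ and $\mathrm E_6$.

\subsection{Fibers of given dimension}
Let $w_a\in W$ be the monodromy of the cameral cover of $a$. Bezrukavnikov's formula \cite{Bez} reads
\begin{equation}\label{eq:bez}
2\dim\Spr_a=\operatorname{ord}_t\mathrm{disc}(a)-r+\dim\tfr^{w_a}.
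\end{equation}
In terms of the threefold, it becomes an analogue of Milnor's formula for plane curves. For quasi-homogeneous singularities, compare \cite[\S2.2]{SXY}.

\begin{lem}\label{lem:milnor}
If $G$ is simply-laced and $a(0)=0$, then $2\dim\Spr_a=\mu(X_a)+\dim\tfr^{w_a}$, where $\mu$ is the Milnor number.
\end{lem}
\begin{proof}
The determinant of multiplication by $F$ on $\Rc$ has degree $rh$ and vanishes exactly on $\Dfr$. So it is a non-zero constant multiple of $\mathrm{disc}$. With $F_a=F(x,a(t))$, we get
\[
\operatorname{ord}_t\mathrm{disc}(a)=\dim\C\{x,t\}/(F_a,\partial_xF_a)=\mu(X_a)+\mu(Y).
\]
The second equality is Teissier's lemma \cite[Chapter II]{Tei}. Since $\mu(Y)=r$, the claim follows from \eqref{eq:bez}.
\end{proof}

\begin{cor}\label{cor:small}
Let $G$ be simply-laced, let $a$ be any germ not contained in $\Dfr$, and put $\delta=\dim\Spr_a$.
\begin{enumerate}[label=\roman*)]
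\item $\Spr_a$ is isomorphic to an affine Springer fiber of a simply-laced semisimple group of rank at most $2\delta$.
\item If $\delta\le4$, then $\Spr_a$ is a product of Jacobian factors of simple plane curve singularities, or it is isomorphic to the fourfold
\[
\Spr\big(\{x^2+y^3+z^3+t^3+\tau yzt=0\}\big)\qquad\text{for some $\tau\in\C$ with }\tau^3\ne-27 .
\]
The latter is homogeneous of type $\mathrm D_4$ and slope $\frac12$. In all cases the homology of $\Spr_a$ is pure.
\end{enumerate}
\end{cor}
\begin{proof}
By Corollary \ref{cor:local} it suffices to treat one factor. So assume that $a(0)=0$ and that $X=X_a$ is singular. By Lemma \ref{lem:milnor}, we have $\mu(X)\le2\delta$.

A general hyperplane section of $X$ is an $\mathrm{ADE}$ singularity, and its Milnor number is at most $\mu(X)$ \cite[Chapter II]{Tei}. Using it to compute $\Spr(X)$ proves i).

If $\delta\le4$, then $\mu(X)\le8$. By Arnold's classification \cite[\S15]{AGV}, either $X=\{f_\Delta+t^2=0\}$ is simple, or $X$ has type $P_8$. In the first case Corollary \ref{cor:iso} i) applies. In the second case $\mu(X)=8$, so $\delta=4$, and $X$ has the stated equation. In the deformation
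\[
x^2+y^3+z^3+u_1yz+u_2y+u_3z+u_4
\]
of $\mathrm D_4$, it is classified by $(\tau t,0,0,t^3)$. This germ is homogeneous of slope $\frac12$.

In both cases $\Spr(X)$ is isomorphic to a homogeneous affine Springer fiber. These have pure homology by \cite{GKM}.
\end{proof}

Two questions remain open. The first is whether the pair $\SPR(X)$ determines $X$ in the simply-laced case. If so, these affine Springer fibers would be classified exactly by Gorenstein terminal threefold singularities. The second is arithmetic. Our isomorphisms are obtained by integrating a vector field along a path, so we do not control their field of definition. A version over finite fields would give identities between orbital integrals on groups of different ranks.

\end{document}
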